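\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem*{nothm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\sA}{\mathsf{A}}
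\newcommand{\rF}{\mathrm{F}}
\newcommand{\Dfp}{D^b_{\mathrm{fp}}}
\newcommand{\Dcoh}{D^b_{\mathrm{coh}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[$p$-adic Langlands for $\SL_2(\Qp)$ and twisted sheaves]{The categorical $p$-adic Langlands correspondence for $\SL_2(\Qp)$ and twisted coherent sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\geq 5$ be a prime. We embed the derived category of smooth $p$-power torsion representations of $\SL_2(\Qp)$ into the category of Ind-coherent sheaves on the Emerton--Gee stack of $\PGL_2$, twisted by a Brauer class of order two. The embedding is obtained by descending the functor of Dotto, Emerton and Gee for $\GL_2(\Qp)$. We then prove that the twist cannot be removed: no embedding into untwisted coherent sheaves is compatible with the mod-$p$ correspondence. We also determine the blocks of locally admissible representations of $\SL_2(\Qp)$ and their centers.
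\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The local Langlands correspondence is now expected to come from a fully faithful functor. For a quasi-split $p$-adic group and coefficients in which $p$ is invertible, the derived category of smooth representations should embed into the category of Ind-coherent sheaves on the stack of Langlands parameters (\cite{BCHN}, \cite{FS}, \cite{Hel}, \cite{Zhu}). For $p$-power torsion coefficients, Emerton, Gee and Hellmann conjecture such an embedding for general linear groups, with the moduli stack of \'etale $(\varphi,\Gamma)$-modules as the stack of parameters (\cite{EGH}, Conjecture 6.1.14).

The $p$-adic conjecture is understood for $\GL_2(\Qp)$ with a fixed central character. Building on work of Colmez (\cite{Col}) and Pa\v{s}k\={u}nas (\cite{Pas}), Johansson, Newton and Wang-Erickson constructed the embedding on locally admissible representations for $p\geq 5$ (\cite{JNWE}), and Dowd extended their result to $p=3$ (\cite{Dow}). Dotto, Emerton and Gee constructed it on all smooth representations for $p\geq 5$ (\cite{DEG}).

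The next group to consider is $\SL_2(\Qp)$, where $L$-packets appear. Here the known correspondences concern irreducible objects. Abdellatif matched packets of mod-$p$ representations with projective Galois representations (\cite{Abd}), and Ban and Strauch did the same for unitary Banach representations (\cite{BS}). In both settings, a parameter whose centralizer is a Klein four-group has a packet with a single member, whereas the complex theory gives four (\cite{LL}). The problem of finding a correspondence in families for $\SL_2(\Qp)$ is raised in the introduction of \cite{JNWE}. The authors report that direct attempts fail because dimensions of Ext-groups do not match, and that they intended to approach the problem through $\GL_2(\Qp)$.

This article solves the problem for $p\geq 5$, and shows that the solution cannot have the form suggested by the conjectures above. Let $\cO$ be the ring of integers in a finite extension of $\Qp$, and let $\cB$ be the category of smooth representations of $H=\SL_2(\Qp)$ on $p$-power torsion $\cO$-modules. Let $\cP$ be the Emerton--Gee stack of the dual group $\PGL_2$ (\cite{Lin}, \cite{Min}).

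Section \ref{algebras} compares the completed group algebras of $\GL_2(\Qp)$ and $H$. The first is free over (a factor of) the second, with a basis of normalizing units. Kozio\l{} used the same structure on pro-$p$-Iwahori-Hecke algebras to transfer an equivalence of categories from $\GL_2(\Qp)$ to $H$ (\cite{Koz}). In Section \ref{stacks} we prove Tate's lifting theorem for families of projective $(\varphi,\Gamma)$-modules. This produces a $\mu_2$-gerbe over $\cP$, whose Brauer class we denote by $\beta$. In Section \ref{embedding} we descend the functor of \cite{DEG} to this gerbe.

\begin{nothm}[Theorem \ref{main} and Corollary \ref{unbounded}]
There is an $\cO$-linear, exact, fully faithful functor
$$\rF_H:\Dfp(\cB)\longrightarrow \Dcoh(\cP,\beta)$$
from bounded complexes with finitely presented cohomology to $\beta$-twisted coherent complexes. It extends to a fully faithful, colimit-preserving functor $D(\cB)\longrightarrow\Ind\Dcoh(\cP,\beta)$.
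\end{nothm}

In Section \ref{packets} we describe $L$-packets and blocks, taking $\cO$ large enough. The supersingular packet of a parameter $\sigma$ corresponds under $\rF_H$ to the irreducible representations, nontrivial on $-1$, of the preimage in $\SL_2$ of the centralizer of $\sigma$. The preimage of a Klein four-group is a quaternion group, which has exactly one such representation. This accounts for the packet with one member, and shows that $\beta\neq 0$. For the blocks we obtain the following.

\begin{nothm}[Theorem \ref{center}]
The blocks of locally admissible representations in $\cB$ correspond to the twist classes of two-dimensional semisimple mod-$p$ Galois representations $\theta$. The center of the block of $\theta$ is $R_\theta^{\Sigma_\theta}$, where $R_\theta$ is the pseudodeformation ring of $\theta$ with fixed determinant and $\Sigma_\theta$ is the group of self-twists of $\theta$.
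\end{nothm}

One might suspect that $\beta$ is an artifact of the construction, and that some other functor takes values in ordinary sheaves. Section \ref{untwisted} rules this out. Let $\tau_*$ be the supersingular representation of $H$ of weight $(p-1)/2$, and let $\sigma_*$ be its parameter.

\begin{nothm}[Theorem \ref{obstruction}]
No object of $\Dcoh(\cP)$ supported at $\sigma_*$ has the same Ext-algebra as $\tau_*$. Hence there is no exact, fully faithful functor $\Dfp(\cB)\longrightarrow\Dcoh(\cP)$ which sends $\tau_*$ to a complex supported at $\sigma_*$.
\end{nothm}

The support of one object is the only compatibility assumed. The functor need not respect the centers of blocks, or even be $\cO$-linear. The proof turns a hypothetical complex into an equivariant matrix factorization of a quadric. The endomorphism algebra of such a factorization is central simple, and we show that no filtered deformation of the Ext-algebra of $\tau_*$ is.

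This theorem does not conflict with the conjecture of \cite{EGH}, which concerns $\GL_d$. It shows that the conjecture cannot be carried over word for word to other groups. A $\mu_2$-gerbe on stacks of parameters, related to Whittaker data, also appears in work of Clausen (\cite{Cla}); we have not compared it with ours. Finally, \cite{JNWE} mentions calculations with the supersingular blocks of $H$, and these may overlap with Subsection \ref{supersingular}.

\section{Notation}\label{notation}

Throughout, $p\geq 5$. Let $E$ be a finite extension of $\Qp$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $k$. Let $\cG$ be the absolute Galois group of $\Qp$ and $\varepsilon$ the cyclotomic character. We view characters of $\cG$ as characters of $\Qp^\times$, normalizing class field theory as in \cite{DEG}. Set
$$\Delta:=\Qp^\times/(\Qp^\times)^2,\qquad \Sigma:=\Hom(\Delta,\{\pm1\}).$$
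Both groups have order $4$, which is invertible in $\cO$.

Put $G=\GL_2(\Qp)$, $K=\GL_2(\Zp)$ and $H=\SL_2(\Qp)$, and let $Z$ be the center of $G$. The determinant identifies $G/ZH$ with $\Delta$. For $j\in\{0,1\}$, set $\zeta_j=\varepsilon^j$ and $\delta_j=\zeta_j\varepsilon^{-1}$. All representations of $G$ and $H$ are smooth, on $\cO$-modules in which each element is killed by a power of $p$. Let $\cA_j$ be the category of representations of $G$ with central character $\zeta_j$, and $\cB_j$ the category of representations of $H$ on which $-1$ acts by $(-1)^j$. Then $\cB=\cB_0\times\cB_1$. We identify $\cB_j$ with the category of representations of $ZH$ on which $Z$ acts by $\zeta_j$.

Derived categories are stable $\infty$-categories, and $\Hom$ is taken in the homotopy category. For coherent and pro-coherent sheaves on formal algebraic stacks we follow \cite{DEG}.

\section{Completed Group Algebras}\label{algebras}

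Fix $j$. Let $\Lambda$ be the quotient of the completed group algebra $\cO[G]\otimes_{\cO[K]}\cO\llbracket K\rrbracket$ on which $Z$ acts by $\zeta_j$, and let $\Lambda^+$ be the corresponding algebra for $ZH$. Objects of $\cA_j$ are $\Lambda$-modules, and objects of $\cB_j$ are $\Lambda^+$-modules. The determinant gives a grading
$$\Lambda=\bigoplus_{d\in\Delta}\Lambda_d,\qquad \Lambda_d=g_d\Lambda^+=\Lambda^+g_d,$$
where $g_d\in G$ is any element whose determinant has class $d$.

For $\chi\in\Sigma$, let $a_\chi$ be the automorphism of $\Lambda$ which multiplies $\Lambda_d$ by $\chi(d)$. Restriction of scalars along $a_\chi$ is the twist $\pi\mapsto\pi(\chi):=\pi\otimes(\chi\circ\det)$. Let $\res:\cA_j\to\cB_j$ be restriction, and put $\ind\tau=\Lambda\otimes_{\Lambda^+}\tau$. These two functors are exact, and each is both left and right adjoint to the other. We have
\begin{equation}\label{mackey}
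\res\ind\tau=\bigoplus_{d\in\Delta}\Lambda_d\otimes_{\Lambda^+}\tau,\qquad \ind\res\pi\cong\bigoplus_{\chi\in\Sigma}\pi(\chi).
\end{equation}
In particular $\tau$ is a direct summand of $\res\ind\tau$. It is the space of vectors fixed by the isomorphisms
$$s_\chi:\ind\tau\longrightarrow(\ind\tau)(\chi),\qquad \lambda\otimes m\longmapsto a_\chi(\lambda)\otimes m.$$

\begin{lem}\label{invariants}
Let $\tau,\tau'\in D(\cB_j)$, and let $\chi\in\Sigma$ act on $\Hom(\ind\tau,\ind\tau')$ by $f\mapsto s_\chi^{-1}\circ f(\chi)\circ s_\chi$. Then $\ind$ induces an isomorphism
$$\Hom(\tau,\tau')\cong\Hom(\ind\tau,\ind\tau')^\Sigma.$$
\end{lem}

\begin{proof}
Adjunction and \eqref{mackey} give $\Hom(\ind\tau,\ind\tau')=\bigoplus_d\Hom(\tau,\Lambda_d\otimes_{\Lambda^+}\tau')$. The element $\chi$ acts on the summand indexed by $d$ by the scalar $\chi(d)$. The summand indexed by $1$ is $\Hom(\tau,\tau')$, embedded by $\ind$.
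\end{proof}

We shall use that $D(\cA_j)$ is compactly generated by $\Dfp(\cA_j)$, and that the compact inductions from $KZ$ of Serre weights form a set of compact generators (\cite{DEG}, Section 1.1).

\begin{propn}\label{perfect}\hfill
\begin{enumerate}
\item The functors $\ind$ and $\res$ preserve $\Dfp$, and $D(\cB_j)$ is compactly generated by $\Dfp(\cB_j)$.
\item Objects of $\Dfp(\cA_j)$ are perfect complexes over $\Lambda$, and objects of $\Dfp(\cB_j)$ are perfect complexes over $\Lambda^+$.
\end{enumerate}
\end{propn}

\begin{proof}
Each of $\ind$ and $\res$ has a right adjoint which commutes with colimits. Hence both preserve finitely presented objects of the abelian categories, and compact objects of the derived categories. An object $\tau\in\Dfp(\cB_j)$ is a summand of $\res\ind\tau$, so it is compact. Since $\ind$ is conservative, $\res$ carries a set of generators to a set of generators. This proves (1).

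As $p\geq 5$, the group $KZ/Z$ has no $p$-torsion. The completed group algebra of $KZ$ with central character $\zeta_j$ is therefore noetherian of finite global dimension. The algebra $\Lambda$ is free over it, so compact inductions of Serre weights are perfect over $\Lambda$. Every object of $\Dfp(\cA_j)$ lies in the thick subcategory which they generate. The claim for $\cB_j$ follows from \eqref{mackey}, because $\Lambda$ is finite free over $\Lambda^+$.
\end{proof}

\section{Projective $(\varphi,\Gamma)$-Modules}\label{stacks}

\subsection{The stacks}

In this section $A$ denotes an algebra of finite type over $\cO/\varpi^a$ for some $a$. The stacks below are limit preserving, so they are determined by their values on such algebras. Let $\bA_A=A(\!(T)\!)$ and $\Gamma=\{\sigma_b:b\in\Zp^\times\}$, with $\varphi(T)=(1+T)^p-1$ and $\sigma_b(T)=(1+T)^b-1$. Fix a topological generator $\gamma$ of $\Gamma$. If $D$ is an \'etale $(\varphi,\Gamma)$-module and $\eta:\Qp^\times\to\cO^\times$ is a continuous character, then $D(\eta)$ denotes the same module with $\varphi$ and $\sigma_b$ multiplied by $\eta(p)$ and $\eta(b)$.

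Let $\cX_j$ be the stack of pairs $(D,\nu)$, where $D$ is a projective \'etale $(\varphi,\Gamma)$-module of rank two and $\nu:\bigwedge^2D\to\bA_A(\delta_j)$ is an isomorphism. It is a noetherian formal algebraic stack (\cite{EG}, \cite{DEG}). For $\chi\in\Sigma$ we have $\bigwedge^2(D(\chi))=\bigwedge^2D$, so
$$t_\chi(D,\nu)=(D(\chi),\nu)$$
defines a strict action of $\Sigma$ on $\cX_j$. We set
$$\cY_j:=[\cX_j/\Sigma],\qquad\cY:=\cY_0\sqcup\cY_1,$$
and we write $q:\cX_j\to\cY_j$ for the quotient map, which is a $\Sigma$-torsor.

Let $\cP$ be the stack of \'etale $(\varphi,\Gamma)$-modules with $\PGL_2$-structure (\cite{Lin}, \cite{Min}). An $A$-point of $\cP$ is an Azumaya algebra $\cE$ of rank four over $\bA_A$, with an \'etale $(\varphi,\Gamma)$-module structure given by ring homomorphisms. When $A$ is finite and local, Fontaine's equivalence identifies these points with continuous homomorphisms $\cG\to\PGL_2(A)$. Since $\End(D(\chi))=\End(D)$, the assignment $D\mapsto\End(D)$ defines a morphism $\cY\to\cP$.

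\subsection{Lifting in families}

Let $x$ be a closed point of $\Spec A$, with residue field $\kappa$. We say that something holds \emph{near $x$} if it holds after $\Spec A$ is replaced by a connected affine \'etale neighborhood of $x$. Finite extensions of $\kappa$ are allowed.

\begin{lem}\label{etale}\hfill
\begin{enumerate}
\item If $\Spec A$ is connected, then $\mu_2(\bA_A)=\{\pm1\}$.
\item Every class in $H^2(\bA_A,\mu_2)$ vanishes near $x$.
\item A class in $H^1(\bA_A,\mu_2)$ which vanishes on $\bA_\kappa$ vanishes near $x$. Every class in $H^1(\bA_\kappa,\mu_2)$ extends to $\bA_A$ near $x$.
\end{enumerate}
\end{lem}

\begin{proof}
All three claims follow from the well-known formula
$$H^i(\bA_A,\mu_2)=H^i(A,\mu_2)\oplus H^{i-1}(A,\ZZ/2)\cup(T),$$
where $(T)$ is the Kummer class of $T$ (compare \cite{BC}). We recall its proof. Let $u:\Spec\bA_A\to\Spec A\llbracket T\rrbracket$ be the inclusion. The map $A[T]\to A\llbracket T\rrbracket$ is regular, because $A[T]$ is excellent. By Popescu's theorem, smooth base change, and relative purity for the affine line, we have $u_*\mu_2=\mu_2$, the sheaf $R^1u_*\mu_2$ is the constant sheaf $\ZZ/2$ on $\{T=0\}$, and the higher direct images vanish. Moreover $H^i(A\llbracket T\rrbracket,\mu_2)=H^i(A,\mu_2)$ by \cite{Gab}. Cup product with $(T)$ splits the resulting long exact sequence.
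\end{proof}

Over finite fields we have Tate's theorem $H^2(\cG,\Fpb^\times)=0$ (\cite{Ser}; see \cite{Koz}, Section 7, for these coefficients). Thus every continuous homomorphism $\cG\to\PGL_2(\Fpb)$ lifts to $\GL_2(\Fpb)$, uniquely up to a twist. A character $\Qp^\times\to\Fpb^\times$ is a square if and only if it is trivial on $-1$. Hence a lift with determinant $\delta_j$ exists for exactly one $j$, and it is unique up to a twist by $\Sigma$.

\begin{propn}\label{lifting}
Let $\cE\in\cP(A)$. Near any closed point $x$, there exist $j$ and $(D,\nu)\in\cX_j(A)$ such that $\End(D)\cong\cE$.
\end{propn}

\begin{proof}
After extending $\kappa$, choose a lift $(D_x,\nu_x)\in\cX_j(\kappa)$ of the fiber $\cE_x$.

We first ignore $\varphi$ and $\Gamma$. Giving a pair $(D,\nu)$ with an isomorphism $\End(D)\cong\cE$ amounts to lifting a $\PGL_2$-torsor on $\Spec\bA_A$ to an $\SL_2$-torsor. The obstruction lies in $H^2(\bA_A,\mu_2)$, and $H^1(\bA_A,\mu_2)$ acts transitively on the isomorphism classes of lifts. By Lemma \ref{etale}, near $x$ there is a lift $(D,\nu)$ whose fiber is $(D_x,\nu_x)$.

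Let $g\in\{\varphi,\gamma\}$. The isomorphisms $g^*D\to D$ which induce the given action of $g$ on $\cE$ and on $\bA_A(\delta_j)$ form a $\mu_2$-torsor over $\bA_A$. The action of $g$ on $D_x$ is a section of its fiber. By Lemma \ref{etale} this section extends near $x$. We obtain semilinear operators $\varphi$ and $\gamma$ on $D$. The composites $\varphi\gamma$ and $\gamma\varphi$ differ by an element of $\mu_2(\bA_A)=\{\pm1\}$. They agree at $x$, so they are equal.

It remains to show that the action of $\gamma$ extends continuously to $\Gamma$. Put $g_s=\gamma^{(p-1)p^s}$. The isomorphism $D\otimes D\cong\cE(\delta_j)$ commutes with $\gamma$, so
$$g_su\otimes g_sv\longrightarrow u\otimes v\qquad(u,v\in D)$$
as $s\to\infty$. Write $\langle u,v\rangle=\nu(u\wedge v)$, choose elements $v_i,v_i'\in D$ with $\sum_i\langle v_i,v_i'\rangle=1$, and set $c_s=\sum_i\langle g_sv_i,v_i'\rangle$. Taking $v=v_i$, pairing the second factor with $v_i'$ and summing over $i$, we get
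$$c_s\,g_su\longrightarrow u\qquad(u\in D).$$
Taking $u=v_i$ and pairing with $v_i'$ once more gives $c_s^2\to1$. For large $s$, the element $c_s$ is therefore a sign times the unique square root of $c_s^2$ in $1+TA\llbracket T\rrbracket$. The action on $D_x$ is continuous, so the sign is eventually $+1$. Hence $c_s\to1$, and $g_su\to u$ for all $u\in D$.

Let $\mathfrak{D}$ be the $A\llbracket T\rrbracket$-span of a finite generating set of $D$. Since $\Gamma$ acts trivially on $A\llbracket T\rrbracket/T$, we conclude that $(g_s-1)\mathfrak{D}\subset T\mathfrak{D}$ for large $s$. By \cite{EG}, Lemma D.28, such an inclusion for one lattice and one $s$ implies that the action of $\gamma^{p-1}$ extends continuously to $1+p\Zp$. We thus have a continuous action of $\Gamma$. By density of $\gamma^{\ZZ}$, it commutes with $\varphi$ and induces the given actions on $\cE$ and $\bA_A(\delta_j)$.
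\end{proof}

\begin{cor}\label{gerbe}
The morphism $\cY\to\cP$ is a $\mu_2$-gerbe, where $-1\in\mu_2$ acts as the automorphism $-1$ of $D$.
\end{cor}

\begin{proof}
Objects lift locally by Proposition \ref{lifting}. Let $(D,\nu)\in\cX_j(A)$ and $(D',\nu')\in\cX_{j'}(A)$, and let $f:\End(D)\to\End(D')$ be an isomorphism in $\cP(A)$. The isomorphisms of $\bA_A$-modules $D\to D'$ which induce $f$ and carry $\nu$ to $\nu'$ form a $\mu_2$-torsor. By uniqueness of lifts over finite fields, $j=j'$ and this torsor has a section at $x$, after extending $\kappa$. By Lemma \ref{etale} it has a section $u$ near $x$. The map $u$ commutes with $\varphi$ and with $\gamma$ up to signs. These two signs define a character $\chi\in\Sigma$ for which $u:D\to D'(\chi)$ is an isomorphism in $\cX_j(A)$. Thus isomorphisms lift locally.

Finally, let $\Spec A$ be connected. An automorphism of $(D,\nu)$ in $\cY$ is a pair $(\chi,u)$, with $u:D\to D(\chi)$ of determinant one. If it induces the identity of $\End(D)$, then $u$ is a scalar with $u^2=1$. Hence $u=\pm1$, and this forces $\chi=1$.
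\end{proof}

\begin{defn}
A sheaf or complex on $\cY$ or $\cX_j$ is \emph{even} (resp.\ \emph{odd}) if the automorphism $-1$ of $D$ acts on it by $+1$ (resp.\ $-1$). Let $\beta\in H^2(\cP,\mathbb{G}_m)$ be the image of the class of the gerbe $\cY$. The category $\Dcoh(\cP,\beta)$ of \emph{$\beta$-twisted coherent complexes} is the odd part of $\Dcoh(\cY)$. The even part is $\Dcoh(\cP)$.
\end{defn}

\section{Embedding of $\SL_2(\Qp)$-Representations into Twisted Sheaves}\label{embedding}

Fix $j$. Let $L$ be a pro-coherent sheaf with a right action of $\Lambda$, and let $\pi$ be a perfect complex over $\Lambda$. Then $L\otimes^{\mathbf{L}}_\Lambda\pi$ is the object of $\Pro\Dcoh$ obtained by tensoring $L$ with a bounded complex of finitely generated projective modules representing $\pi$. The same applies to $\Lambda^+$. By Proposition \ref{perfect}, this covers all objects of $\Dfp$.

\begin{thm}[\cite{DEG}, Theorem 1.1.1]\label{degthm}
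There is a pro-coherent sheaf $L_\infty$ of right $\Lambda$-modules on $\cX_j$ such that $\rF(\pi)=L_\infty\otimes^{\mathbf{L}}_\Lambda\pi$ defines a fully faithful functor $\rF:\Dfp(\cA_j)\to\Dcoh(\cX_j)$.
\end{thm}

The sheaf $L_\infty$ is constructed in \cite{DEG}, Sections 4 and 5. One forms Colmez's $G$-module $D^\natural\boxtimes\bP^1$ for the universal $(\varphi,\Gamma)$-module over each smooth chart, and descends to $\cX_j$. One then passes to a right action and applies a fixed twist.

\begin{lem}\label{twisting}
The sheaf $L_\infty$ is odd. There are isomorphisms $\iota_\chi:L_\infty\to t_\chi^*L_\infty$ for $\chi\in\Sigma$, which satisfy the cocycle condition and the relation
\begin{equation}\label{semilinear}
\iota_\chi(v\lambda)=\iota_\chi(v)\,a_\chi(\lambda)\qquad(\lambda\in\Lambda).
\end{equation}
\end{lem}

\begin{proof}
The compatibility of $D\boxtimes\bP^1$ with twists is due to Colmez. We go through his formulas (\cite{Col}, Section II.1), since we need the exact signs and arbitrary coefficients. The module $D\boxtimes\bP^1$ consists of the pairs $(z_1,z_2)\in D\times D$ with $(1-\varphi\psi)z_1=w_D((1-\varphi\psi)z_2)$, where
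$$w_D(z)=\lim_{n\to\infty}\ \sum_{i\in\Zp^\times\bmod p^n}\zeta_j(i)^{-1}(1+T)^i\,\sigma_{-i^2}\,\varphi^n\psi^n\big((1+T)^{-1/i}z\big).$$
The automorphism $-1$ of $D$ acts on these pairs by $-1$, so $L_\infty$ is odd.

Passing from $D$ to $D(\chi)$ multiplies both $\varphi$ and $\psi$ by $\chi(p)$, and multiplies $\sigma_b$ by $\chi(b)$. Hence $w_{D(\chi)}=\chi(-1)w_D$, and
$$\iota_\chi(z_1,z_2):=(z_1,\chi(-1)z_2)$$
is an isomorphism of topological $A$-modules $D\boxtimes\bP^1\to D(\chi)\boxtimes\bP^1$. Clearly $\iota_{\chi\chi'}=\iota_\chi\iota_{\chi'}$. We check the relation $g\,\iota_\chi(z)=\chi(\det g)\,\iota_\chi(gz)$ on generators of $G$.
\begin{itemize}
\item The center acts by $\zeta_j$ on both sides.
\item The matrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ exchanges $z_1$ and $z_2$. This gives the factor $\chi(-1)$.
\item For $b\in\Zp^\times$, the matrix $\diag(b,1)$ sends $z$ to $(\sigma_bz_1,\zeta_j(b)\sigma_b^{-1}z_2)$. This gives the factor $\chi(b)$.
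\item The element $\diag(p,1)z$ is glued from $\varphi(z_1)$ and $\zeta_j(p)\psi(z_2)$. This gives the factor $\chi(p)$.
\item For $b\in p\Zp$, the element $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)z$ is glued from $(1+T)^bz_1$ and $u_b(\varphi\psi z_2)$. The operator $u_b$ is composed of scalars, powers of $1+T$, one operator $\sigma_c$ with $c$ a square, and two copies of $w_D$. It is therefore the same for $D$ and $D(\chi)$.
\end{itemize}
Changing the operators of $D$ by signs does not change the lattice $D^\natural$. The submodule $D^\natural\boxtimes\bP^1$ is cut out by the condition that the first coordinate of $\diag(p^n,1)z$ lie in $D^\natural$ for all $n$, so $\iota_\chi$ respects it. The maps $\iota_\chi$ commute with change of coefficients, and hence descend to $\cX_j$. As $\chi$ is quadratic, passing to the right action and applying a fixed twist yields \eqref{semilinear}.
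\end{proof}

The $\iota_\chi$ form a descent datum along $q$, and by \eqref{semilinear} they commute with $\Lambda^+$. They give an action of $\Sigma$ on $q_*L_\infty$, and
$$L^+:=(q_*L_\infty)^\Sigma$$
is an odd pro-coherent sheaf of right $\Lambda^+$-modules on $\cY_j$ with $q^*L^+=L_\infty$. For $\tau\in\Dfp(\cB_j)$ we define
$$\rF_H(\tau):=L^+\otimes^{\mathbf{L}}_{\Lambda^+}\tau.$$

\begin{thm}\label{main}
The functors $\rF_H$ for $j=0,1$ define an $\cO$-linear, exact, fully faithful functor
$$\rF_H:\Dfp(\cB)\longrightarrow\Dcoh(\cP,\beta).$$
There are natural isomorphisms $q^*\circ\rF_H\cong\rF\circ\ind$ and $\rF_H\circ\res\cong q_*\circ\rF$.
\end{thm}

\begin{proof}
Since $\cY=\cY_0\sqcup\cY_1$, we may fix $j$. The first isomorphism is
$$q^*\rF_H(\tau)=L_\infty\otimes^{\mathbf{L}}_{\Lambda^+}\tau=L_\infty\otimes^{\mathbf{L}}_\Lambda\ind\tau.$$
By \eqref{semilinear}, right multiplication by $g_d$ maps $L^+$ isomorphically onto the summand of $q_*L_\infty$ on which each $\chi$ acts by $\chi(d)$. Hence $q_*L_\infty=L^+\otimes_{\Lambda^+}\Lambda$, which gives the second isomorphism.

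It follows that $\rF_H(\tau)$ is a direct summand of $\rF_H(\res\ind\tau)=q_*\rF(\ind\tau)$. The latter lies in $\Dcoh(\cY_j)$, by Theorem \ref{degthm} and finiteness of $q$. So does $\rF_H(\tau)$, and it is odd because $L^+$ is.

We turn to full faithfulness. By \eqref{semilinear}, the rule $v\otimes m\mapsto\iota_\chi(v)\otimes m$ defines an isomorphism
$$\alpha_\chi:\rF(\pi(\chi))\longrightarrow t_\chi^*\rF(\pi),$$
natural in $\pi$. The descent datum on $q^*\rF_H(\tau)=L_\infty\otimes^{\mathbf{L}}_{\Lambda^+}\tau$ is $\iota_\chi\otimes\mathrm{id}$. Since $s_\chi(1\otimes m)=1\otimes m$, the corresponding descent datum on $\rF(\ind\tau)$ is $\alpha_\chi\circ\rF(s_\chi)$. For $f\in\Hom(\ind\tau,\ind\tau')$, the action of $\chi$ defined by these descent data therefore sends $\rF(f)$ to
$$\rF(s_\chi)^{-1}\circ\alpha_\chi^{-1}\circ t_\chi^*\rF(f)\circ\alpha_\chi\circ\rF(s_\chi)=\rF\big(s_\chi^{-1}\circ f(\chi)\circ s_\chi\big).$$
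In other words, the bijection
$$\rF:\Hom(\ind\tau,\ind\tau')\longrightarrow\Hom\big(q^*\rF_H(\tau),q^*\rF_H(\tau')\big)$$
of Theorem \ref{degthm} is $\Sigma$-equivariant. By Lemma \ref{invariants}, $\ind$ identifies the invariants on the left with $\Hom(\tau,\tau')$. Since $q$ is a torsor under a group of invertible order, $q^*$ identifies the invariants on the right with $\Hom(\rF_H(\tau),\rF_H(\tau'))$. The induced bijection is the map given by $\rF_H$, because $q^*\circ\rF_H\cong\rF\circ\ind$.
\end{proof}

\begin{cor}\label{unbounded}
The functor $\rF_H$ extends to a fully faithful, colimit-preserving functor $D(\cB)\to\Ind\Dcoh(\cP,\beta)$.
\end{cor}

\begin{proof}
By Proposition \ref{perfect} we have $D(\cB)=\Ind\Dfp(\cB)$, and Ind-completion preserves full faithfulness.
\end{proof}

\section{$L$-Packets and Blocks}\label{packets}

\subsection{Supersingular packets}\label{supersingular}

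The group $H$ has $p$ supersingular representations $\tau_0,\dots,\tau_{p-1}$ over $\Fpb$. A supersingular representation of $G$ of weight $r$ restricts to $\tau_r\oplus\tau_{p-1-r}$ (\cite{Abd}). The parameter $\sigma$ of the packet $\{\tau_r,\tau_{p-1-r}\}$ is the projectivization of the representation of $\cG$ induced from $\omega_2^{r+1}$, where $\omega_2$ is a fundamental character of level two. When $r=(p-1)/2$ we write $\tau_*$ and $\sigma_*$.

The centralizer $S_\sigma\subset\PGL_2(\Fpb)$ is isomorphic to the group of self-twists of a lift of $\sigma$. It has order two if $\sigma\neq\sigma_*$. The centralizer of $\sigma_*$ is a Klein four-group $V$, which is also the image of $\sigma_*$. From now on we take $E$ large enough that the finitely many objects occurring in this subsection are defined over $k$.

Let $\widetilde{S}_\sigma$ be the automorphism group of the point of $\cY$ above $\sigma$. By Corollary \ref{gerbe} it is an extension of $S_\sigma$ by $\{\pm1\}$. It embeds in $\SL_2(k(\!(T)\!))$, where $-1$ is the only element of order two. Hence $\widetilde{S}_\sigma$ is cyclic of order four if $\sigma\neq\sigma_*$, and is the quaternion group of order eight if $\sigma=\sigma_*$. In both cases it is isomorphic to the preimage of $S_\sigma$ in $\SL_2(\Fpb)$.

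We need two facts about a supersingular representation $\pi\in\cA_j$ with Galois representation $\theta$ (\cite{DEG}, Section 1.1, together with \cite{JNWE}, Section 1.2).
\begin{itemize}
\item The completion of $\cX_j$ at the closed point $\theta$ is $[\Spf R/\mu_2]$, where $R$ is the deformation ring of $\theta$ with determinant $\delta_j$. The objects of $\Dcoh(\cX_j)$ supported at $\theta$ form the category $\Dcoh([\Spf R/\mu_2])$.
\item The complex $\rF(\pi)$ is the odd skyscraper sheaf of length one at $\theta$.
\end{itemize}
As $p$ is odd, $R$ is also the deformation ring of the projectivization $\sigma$ of $\theta$. The completion of $\cP$ at $\sigma$ is $[\Spf R/S_\sigma]$. A $\mu_2$-gerbe on this stack is determined by its restriction to the closed point, so the completion of $\cY$ is $[\Spf R/\widetilde{S}_\sigma]$. Descending the first fact along $q$, we obtain the following.

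\begin{lem}\label{local}
The objects of $\Dcoh(\cY)$ supported at $\sigma$ form the bounded derived category of finitely generated $R\rtimes\widetilde{S}_\sigma$-modules with cohomology of finite length. The same holds for $\Dcoh(\cP)$ and $R\rtimes S_\sigma$.
\end{lem}

\begin{propn}\label{packet}
The functor $\rF_H$ induces a bijection from the packet of $\sigma$ to the set of irreducible representations of $\widetilde{S}_\sigma$ on which $-1$ acts by $-1$, viewed as skyscraper sheaves at $\sigma$.
\end{propn}

\begin{proof}
By Theorem \ref{main} we have $\rF_H(\res\pi)=q_*\rF(\pi)$. This is the skyscraper sheaf given by the induction to $\widetilde{S}_\sigma$ of the nontrivial character of $\{\pm1\}$. Its irreducible summands are the representations in the statement. By full faithfulness they correspond to the irreducible summands of $\res\pi$.
\end{proof}

\begin{remark}
The element $-1$ is a commutator in the quaternion group, so $\cY$ carries no odd line bundle. Therefore $\beta$ has order exactly two.
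\end{remark}

We now examine $\sigma_*$ more closely. Let $\chi_1,\chi_2,\chi_3$ be the nontrivial characters of $V$, and let $\chi_0=1$. The Lie algebra of $\PGL_2$ is a sum of three lines. On the $i$-th line, $V$ acts by $\chi_i$ and $\cG$ acts by the nontrivial quadratic character $\chi_i\circ\sigma_*$. The mod-$p$ cyclotomic character is not quadratic, since $p\geq5$. By local duality and the Euler characteristic formula, each line has $H^0=H^2=0$ and one-dimensional $H^1$. As the order of $V$ is invertible, we may choose coordinates such that
\begin{equation}\label{ring}
R=\cO\llbracket x_1,x_2,x_3\rrbracket,\qquad v(x_i)=\chi_i(v)x_i\quad(v\in V).
\end{equation}
We put $x_0=\varpi$. Then $x_0,\dots,x_3$ is a regular system of parameters for the maximal ideal $\mm$ of $R$.

\begin{defn}
Let $\sA$ be the graded $k$-algebra generated by elements $\xi_0,\xi_1,\xi_2,\xi_3$ of degree one and square zero, subject to
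$$\xi_0\xi_a=-\xi_a\xi_0,\qquad\xi_a\xi_b=\xi_b\xi_a\qquad(1\leq a,b\leq3).$$
\end{defn}

\begin{propn}\label{ext}
We have $\Ext^*_{\cB}(\tau_*,\tau_*)\cong\sA$.
\end{propn}

\begin{proof}
By Proposition \ref{packet}, $\rF_H(\tau_*)$ is the two-dimensional representation $U$ of the quaternion group. Theorem \ref{main} and Lemma \ref{local} give
$$\Ext^*_{\cB}(\tau_*,\tau_*)\cong\big(\Ext^*_R(k,k)\otimes_k\End_k(U)\big)^V.$$
Here $\Ext^*_R(k,k)$ is an exterior algebra on classes $y_0,\dots,y_3$, and $V$ acts on $y_i$ by $\chi_i$. The algebra $\End_k(U)$ has a basis of units $u_0=1,u_1,u_2,u_3$, where $V$ acts on $u_i$ by $\chi_i$ and $u_1,u_2,u_3$ anticommute. The elements $\xi_i=y_i\otimes u_i$ satisfy the relations of $\sA$. Their sixteen square-free monomials form a basis of the invariants, and the same monomials span $\sA$.
\end{proof}

\subsection{Blocks and their centers}

The locally admissible objects of $\cA_j$ form a product of blocks $\cA_\theta$, indexed by semisimple two-dimensional mod-$p$ representations $\theta$ of $\cG$ with determinant $\delta_j$. We consider $\theta$ which are sums of absolutely irreducible $k$-representations; any $\theta$ has this form after enlarging $E$. Let $R_\theta$ be the pseudodeformation ring of $\theta$ with determinant $\delta_j$. Let $J_\theta$ be the direct sum of the injective envelopes in $\cA_\theta$ of its irreducible objects.

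\begin{thm}[\cite{Pas}, Theorem 1.5 and Sections 6--10; see also \cite{JNWE}, Section 3]\label{pasthm}
The center of $\cA_\theta$, which is the center of $\End_G(J_\theta)$, is naturally isomorphic to $R_\theta$. The ring $R_\theta$ is a domain, and $\End_G(J_\theta)$ is a torsion-free $R_\theta$-module.
\end{thm}

The isomorphism is determined by Colmez's functor, and so is compatible with twisting by $\Sigma$. Let $\Sigma_\theta\subset\Sigma$ be the stabilizer of $\theta$.

\begin{lem}\label{faithful}
The group $\Sigma_\theta$ acts faithfully on $R_\theta$.
\end{lem}

\begin{proof}
Let $1\neq\chi\in\Sigma_\theta$. If $\theta$ is irreducible, then $\chi$ corresponds to an involution in $S_\sigma$. Its $(-1)$-eigenspace in the Lie algebra of $\PGL_2$ is a nonzero $\cG$-module, which has nonzero $H^1$ by the Euler characteristic formula. Thus $\chi$ acts nontrivially on the tangent space of $R_\theta$.

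If $\theta$ is reducible, lift it to a sum $\eta_1\oplus\eta_2$ of $\cO^\times$-valued characters with product $\delta_j$. Choose $g\in\cG$ with $\chi(g)=-1$ and with nontrivial image in the pro-$p$ completion of $\Qp^\times$. For a suitable character $\eta\equiv1\pmod\varpi$, the trace of $g$ on $\eta_1\eta\oplus\eta_2\eta^{-1}$ is nonzero. The universal trace of $g$ is therefore a nonzero element of $R_\theta$, and $\chi$ multiplies it by $-1$.
\end{proof}

Let $\cB_\theta\subset\cB_j$ be the full subcategory of those $\tau$ for which $\ind\tau$ lies in $\prod_{\theta'\in\Sigma\theta}\cA_{\theta'}$. It depends only on the orbit $\Sigma\theta$. As $j$ varies, these orbits correspond to the twist classes of semisimple two-dimensional mod-$p$ representations.

\begin{thm}\label{center}
The category of locally admissible representations of $H$ is the product of the categories $\cB_\theta$, taken over $j$ and over the orbits $\Sigma\theta$. Each $\cB_\theta$ is indecomposable, and its center is $R_\theta^{\Sigma_\theta}$.
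\end{thm}

\begin{proof}
Let $\tau\in\cB_j$ be locally admissible. Decompose $\ind\tau$ according to the $\Sigma$-orbits of blocks. The maps $s_\chi$ preserve this decomposition, so it induces a decomposition of their fixed space $\tau$. This proves the first claim. In the same way, the ring
$$\Big(\prod_{\theta'\in\Sigma\theta}R_{\theta'}\Big)^\Sigma=R_\theta^{\Sigma_\theta}$$
commutes with the $s_\chi$, and so acts naturally on all objects of $\cB_\theta$.

Write $J=J_\theta$. By adjunction, $\res J$ is an injective cogenerator of $\cB_\theta$. The center of $\cB_\theta$ therefore embeds in the center of
$$\End_H(\res J)=\bigoplus_{\chi\in\Sigma_\theta}\Hom_G(J,J(\chi)).$$
For $\chi\in\Sigma_\theta$ we have $J(\chi)\cong J$, so each summand is torsion-free over $R_\theta$ and contains a unit. Compatibility with twisting gives $cr=\chi(r)c$ for $c\in\Hom_G(J,J(\chi))$ and $r\in R_\theta$.

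Let $c=\sum_\chi c_\chi$ be central. Commuting it with $r\in R_\theta$ gives $(r-\chi(r))c_\chi=0$. By Lemma \ref{faithful} and torsion-freeness, $c_\chi=0$ for $\chi\neq1$. Thus $c$ is central in $\End_G(J)$, so $c\in R_\theta$. It commutes with a unit in each summand, so $c\in R_\theta^{\Sigma_\theta}$. This ring acts faithfully on $J$, and is therefore the center of $\cB_\theta$. It is local, so $\cB_\theta$ is indecomposable.
\end{proof}

\section{Comparison with Untwisted Sheaves}\label{untwisted}

In this section $R$ and $V$ are as in \eqref{ring}, and we set
$$w_0:=x_0^2+x_1^2+x_2^2+x_3^2\in R^V.$$

\subsection{Matrix factorizations}

Let $w\in\mm$ be nonzero and $V$-invariant. A \emph{matrix factorization} of $w$ is a $\ZZ/2$-graded finite free $R$-module $P$ with an odd endomorphism whose square is $w$. For two matrix factorizations $P$ and $P'$, the module $\Hom_R(P,P')$ is a $\ZZ/2$-graded complex, and we write $H(P,P')$ for its total cohomology. We use two standard results.
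\begin{itemize}
\item The homotopy category of matrix factorizations of $w$ is the singularity category of $R/w$ (\cite{Eis}, \cite{Buc}).
\item If $R/w$ has an isolated singularity, then the residue field generates this category under shifts, cones and direct summands. This is due to Schoutens; see \cite{KMV}, Appendix A.
\end{itemize}
The link between quadrics and Clifford algebras in the next proof goes back to \cite{BEH}.

\begin{lem}\label{simple}
Let $P$ be a $V$-equivariant matrix factorization of $w$, and let $B=H(P,P)^V$.
\begin{enumerate}
\item If $w\notin\mm^2$, then $B=0$.
\item If $w=w_0$, then $B$ is zero or a central simple $k$-algebra.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1) the ring $R/w$ is regular, so its singularity category vanishes.

Let $w=w_0$. Since $\partial w/\partial x_i=2x_i$ for $i\geq1$, the ring $R/w$ has an isolated singularity. Its residue field corresponds to the $V$-equivariant Koszul factorization
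$$Q={\textstyle\bigwedge}^*R^4,\qquad d_Q=\sum_{i=0}^3x_i(l_i+l_i^*),$$
where $l_i$ and $l_i^*$ are exterior multiplication and contraction with respect to the standard basis. The operators $e_i=l_i-l_i^*$ anticommute with each other and with all $l_b+l_b^*$, and satisfy $e_i^2=-1$. The $R$-algebra generated by the $l_b+l_b^*$ is, as a complex, the Koszul complex of $(2x_0,\dots,2x_3)$. It follows that $C:=H(Q,Q)$ is the Clifford algebra over $k$ on $e_0,\dots,e_3$. It is central simple, and $V$ acts on $e_i$ by $\chi_i$.

Graded $C$-modules are semisimple and $Q$ is a generator. Hence, in the homotopy category, $P$ is a direct summand of a finite sum of shifts of $Q$. Therefore $H(P,P)=\End_C(N)$, where $N$ is the finite-dimensional right $C$-module $H(Q,P)$. Taking invariants gives
$$B=\End_{C\rtimes V}(N).$$
It suffices to show that $C\rtimes V$ is central simple.

A nontrivial element $v\in V$ changes the signs of exactly two generators $e_a,e_b$, with $1\leq a<b\leq3$. It acts on $C$ as conjugation by $f_v=e_ae_b$, so $v':=f_v^{-1}v$ centralizes $C$. The square of $v'$ is a nonzero scalar. For distinct nontrivial elements $v_1,v_2$, the units $f_{v_1}$ and $f_{v_2}$ anticommute, and so
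$$v_1'v_2'=f_{v_2}^{-1}f_{v_1}^{-1}v_1v_2=-f_{v_1}^{-1}f_{v_2}^{-1}v_2v_1=-v_2'v_1'.$$
Thus $C\rtimes V$ is the tensor product of $C$ with the quaternion algebra generated by $v_1'$ and $v_2'$.
\end{proof}

\subsection{The obstruction}

\begin{lem}\label{rigid}\hfill
\begin{enumerate}
\item Every $k$-linear graded derivation of $\sA$ of degree $-1$ kills $\xi_1,\xi_2,\xi_3$.
\item Let $B$ be a $\ZZ/2$-graded $k$-algebra with a finite multiplicative filtration $k=B_0\subset B_1\subset\cdots$ by graded subspaces. Assume that $\operatorname{gr}B\cong\sA$, and that $B_i/B_{i-1}$ has parity $i$. Then the center of $B$ is larger than $k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a\neq b$ lie in $\{1,2,3\}$. Applying a derivation $\partial$ of degree $-1$ to the relation $\xi_a\xi_b-\xi_b\xi_a=0$ gives
$$2\,\partial(\xi_a)\,\xi_b-2\,\partial(\xi_b)\,\xi_a=0.$$
Since $\partial(\xi_a)$ and $\partial(\xi_b)$ are scalars, both vanish. This proves (1).

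For (2), let $z_i\in B_1$ be the odd lift of $\xi_i$. These four elements generate $B$. An even element of $B_2$ with trivial image in $\sA$ is a scalar. Hence the elements
$$z_a^2,\qquad c_{ab}:=z_az_b-z_bz_a,\qquad c_a:=z_0z_a+z_az_0$$
lie in $k$. From $0=z_a^2z_b-z_bz_a^2=2c_{ab}z_a$ we see that $z_1,z_2,z_3$ commute. Next,
$$z_0z_1z_2-z_1z_2z_0=c_1z_2-c_2z_1.$$
Exchanging the indices $1$ and $2$ preserves the left side and changes the sign of the right side, so both sides vanish. Thus $z_1z_2$ is central. It is not a scalar, since $\xi_1\xi_2\neq0$.
\end{proof}

\begin{thm}\label{obstruction}
Let $M\in\Dcoh(\cP)$ be supported at $\sigma_*$. Then the graded rings $\Ext^*(M,M)$ and $\Ext^*_{\cB}(\tau_*,\tau_*)$ are not isomorphic. In particular, no exact, fully faithful functor $\Dfp(\cB)\to\Dcoh(\cP)$ sends $\tau_*$ to a complex supported at $\sigma_*$.
\end{thm}

\begin{proof}
By Proposition \ref{ext}, we may assume for a contradiction that $\Ext^*(M,M)\cong\sA$ as graded rings. Then $\End(M)$ is a field with the same cardinality as $k$, and $\mm^V$ acts on it nilpotently, hence by zero. So $\End(M)=k$. The relations of $\sA$ have integer coefficients, so we may take the isomorphism to be $k$-linear.

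The ring $R\rtimes V$ has finite global dimension. By Lemma \ref{local}, we can represent $M$ by a bounded complex $(P,d)$ of finite free $R$-modules with a semilinear action of $V$. The bounded differential graded algebra $\mathsf{E}=\End_R(P)^V$ has cohomology $\sA$.

\emph{Step 1: a matrix factorization.} Let $w\in\mm^V$ be nonzero. It acts by zero on $M$, so $w=dh_1+h_1d$ for some $h_1\in\mathsf{E}^{-1}$. We extend $h_0=d$ and $h_1$ to a system of higher homotopies, as in \cite{Eis}, Section 7. Suppose that $r\geq2$ and that $h_0,\dots,h_{r-1}$ have been chosen. Then $\sum_{0<a<r}h_ah_{r-a}$ is a cocycle of degree $2-2r<0$, and hence a coboundary. We may therefore choose $h_r\in\mathsf{E}^{1-2r}$ such that
$$\sum_{a=0}^rh_ah_{r-a}=0.$$
The finite sum $h=\sum_rh_r$ satisfies $h^2=w$. Thus $(P,h)$ is a $V$-equivariant matrix factorization of $w$. Let $B=H(P,P)^V$, which is the cohomology of $\mathsf{E}$ with respect to the graded commutator $[h,-]$.

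\emph{Step 2: a spectral sequence.} Adjoin a central variable $t$ of degree two, and give $\mathsf{E}[t^{\pm1}]$ the differential $[\sum_rt^rh_r,-]$. Its cohomology is the two-periodic form of $B$. The filtration by powers of $t$ is multiplicative, and is finite in each degree. We obtain a convergent spectral sequence of algebras with first page $\sA[t^{\pm1}]$. Its $r$-th differential $d_r$ is a $k[t^{\pm1}]$-linear derivation, which raises the exponent of $t$ by $r$ and lowers the degree in $\sA$ by $2r-1$.

The first differential is $t[h_1,-]$. By Lemma \ref{rigid}(1) it kills $\xi_1,\xi_2,\xi_3$. Write $d_1(\xi_0)=\ell(w)t$ with $\ell(w)\in k$. The homotopy $h_1$ is unique up to a coboundary, since $\sA^{-1}=0$. A linear combination of homotopies is a homotopy for the same linear combination of elements $w$. Hence $\ell$ extends to an $\cO$-linear map $\mm^V\to k$.

Suppose that $\ell(w)=0$. Then $d_1=0$. For $r\geq2$, the differential $d_r$ kills the generators $\xi_i$ for degree reasons, so it vanishes as well. Consequently $B$ has a filtration as in Lemma \ref{rigid}(2). In particular, $B$ is nonzero and its center is larger than $k$.

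\emph{Step 3: the choice of $w$.} If $\ell(w_0)=0$, take $w=w_0$. Step 2 then contradicts Lemma \ref{simple}(2). If $\ell(w_0)\neq0$, choose $c\in\cO$ with $\ell(\varpi+cw_0)=0$, and take $w=\varpi+cw_0$. This element does not lie in $\mm^2$, so Step 2 contradicts Lemma \ref{simple}(1).
\end{proof}

\begin{remark}
It is instructive to see where the argument breaks down for twisted sheaves. There $C\rtimes V$ is replaced by the odd part of $C\rtimes\widetilde{S}_{\sigma_*}$. The lifts of $v_1$ and $v_2$ to the quaternion group anticommute, so the elements $v_1'$ and $v_2'$ of Lemma \ref{simple} commute. The resulting algebra has a four-dimensional center, which matches the central elements $1,\xi_1\xi_2,\xi_1\xi_3,\xi_2\xi_3$ of $\sA$.
\end{remark}

\end{document}
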